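\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,esint}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\usepackage[left=2.61cm,right=2.61cm,top=2.72cm,bottom=2.72cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{{\mathbb{R}^N}}
\newcommand{\Cell}{\mathcal{C}}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[A Calder\'on-Zygmund inequality for entire spacelike graphs]{A Lorentz invariant Calder\'on-Zygmund inequality for entire spacelike graphs}
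\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an entire spacelike graph of dimension $N\ge2$ in the Lorentz-Minkowski space, or in a pseudo-Euclidean space $\R^{N,k}$ of any index $k$. We prove that for every $q\in[2,\infty)$ its second fundamental form $A$ and its mean curvature $H$ satisfy
\[
\int_M|A|^q\,d\mu\le C(N,q)\int_M|H|^q\,d\mu ,
\]
where $\mu$ is the induced measure. No smallness, gradient bound, completeness or condition at infinity is assumed. The inequality fails for $q\le 2-1/N$, so that $2$ is the least exponent which is admissible in all dimensions. The case $H=0$ is the Bernstein theorem of Calabi, Cheng-Yau and Jost-Xin. We deduce an Allard type estimate without flatness or density assumptions, a global weighted $W^{2,q}$ estimate for the electrostatic Born-Infeld equation, and an affine invariant $L^q$ version of Calabi's third order estimate for the Monge-Amp\`ere operator.
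\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In Maxwell's electrostatics the potential $u$ generated by a charge density $\rho$ solves $-\Delta u=\rho$, and its regularity is governed by the Calder\'on-Zygmund inequality
\begin{equation}\label{eq:CZlin}
\int_\RN|D^2u|^q\,dx\le C(N,q)\int_\RN|\rho|^q\,dx,\qquad 1<q<\infty .
\end{equation}
Harmonic polynomials show that \eqref{eq:CZlin} requires a condition at infinity. In the model of Born and Infeld \cite{BoIn}, Poisson's equation is replaced by
\begin{equation}\label{eq:BI}\tag{$\mathcal{BI}$}
-\dv\left(\frac{Du}{\sqrt{1-|Du|^2}}\right)=\rho\quad\hbox{in }\RN ,
\end{equation}
which prescribes the mean curvature of the graph of $u$ in the Lorentz-Minkowski space. Locally \eqref{eq:BI} is worse than Poisson's equation, since its ellipticity ratio blows up as $v:=\sqrt{1-|Du|^2}$ tends to zero. Globally it is more rigid: by the theorem of Calabi \cite{Ca70} and Cheng and Yau \cite{CY}, all the entire solutions with $\rho=0$ are affine.

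The regularity theory for \eqref{eq:BI} starts with the work of Bartnik and Simon \cite{BS} on bounded data. For unbounded data, it has mostly been developed for the minimizer $u_\rho$ of the energy
\[
I_\rho(u)=\int_\RN\left(1-\sqrt{1-|Du|^2}\right)dx-\int_\RN\rho u\,dx
\]
among the functions $u\in D^{1,2}(\RN)$ with $|Du|\le1$. If $N\ge3$, this minimizer exists and is unique when $\rho\in L^m(\RN)$, $1\le m\le 2_*:=\frac{2N}{N+2}$ (see \cite{BDP}). Bonheure and Iacopetti \cite{BI19} proved that $u_\rho\in W^{2,2}_{loc}$ if in addition $\rho\in L^q$ with $q>2N$, and they pointed out that \eqref{eq:BI} lies outside the nonlinear Calder\'on-Zygmund theory. For $q>N$, it is now known from \cite{Ha,BI23} that $u_\rho$ is strictly spacelike and of class $W^{2,q}_{loc}$; here a gradient bound comes first, and the linear theory is applied afterwards. This scheme cannot work for $q<N$, because $v$ may vanish, and for $q<N-1$ the graph may even contain light segments \cite{BIMM}. Byeon, Ikoma, Malchiodi and Mari \cite{BIMM} nevertheless obtained local $L^2$ bounds for the second fundamental form when $\rho\in L^2_{loc}$. Recently De Filippis and Mingione \cite{DM} found the exact threshold for light segments, proved higher integrability of $1/v$ for $2\le q\le N$, and bounded $1/v$ by the exponential of the $L^{N,1}$ norm of $\rho$. As they explain, the last estimate is a stability statement for the Calabi-Cheng-Yau theorem within the class of finite energy solutions.

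Finite energy, the function $v$ and the measure $dx$ all refer to a fixed observer. The Calabi-Cheng-Yau theorem does not, and it holds in any codimension \cite{Is,JX}. We therefore work in the following setting. Let $\R^{N,k}$ be the space $\RN\times\R^k$ with the bilinear form $\la(x,\xi),(x',\xi')\ra=x\cdot x'-\xi\cdot\xi'$, so that $\R^{N,1}$ is the Lorentz-Minkowski space.

\begin{definition}\label{def:entire}
An \emph{entire spacelike graph} is a set $M=\{(x,u(x));\ x\in\RN\}\subset\R^{N,k}$, where $u\in C^\infty(\RN,\R^k)$ and the operator norm of $Du$ satisfies $\|Du(x)\|<1$ at every point. We denote by $\mu$ the induced measure, by $A$ the second fundamental form and by $H=\tr A$ the mean curvature vector.
\end{definition}

The supremum of $\|Du\|$ may be equal to $1$, and the induced metric may be incomplete. Comparing \eqref{eq:CZlin} with the Calabi-Cheng-Yau theorem, one is led to ask whether they are two cases of a single estimate.

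\begin{question}\label{q1}
Does $\|H\|_{L^q(\mu)}$ control $\|A\|_{L^q(\mu)}$ on every entire spacelike graph, with a universal constant?
\end{question}

In Euclidean space the answer is negative, because of the minimal graphs of \cite{BDG} or, in codimension two, of the graphs of holomorphic functions. Accordingly, the nonlinear Calder\'on-Zygmund inequalities of \cite{GP,DDM} involve a priori information on the geometry of the submanifold. Our main result is that the answer to Question \ref{q1} is positive for $q\ge2$.

\begin{theorem}\label{mainteo}
Let $N\ge2$, $k\ge1$ and $2\le q<\infty$. There exists a constant $C$, depending only on $N$ and $q$, such that every entire spacelike graph $M\subset\R^{N,k}$ satisfies
\begin{equation}\label{eq:main}
\int_M|A|^q\,d\mu\le C\int_M|H|^q\,d\mu .
\end{equation}
\end{theorem}

The inequality is invariant under all the isometries and dilations of $\R^{N,k}$. To our knowledge it is new for $k=1$ as well. If $H=0$ it says that $M$ is a plane, and applied to $\e u$, with $u\in C_c^\infty(\RN)$ and $\e\to0$, it gives back \eqref{eq:CZlin} for $q\ge2$. Unlike \eqref{eq:CZlin}, it does not extend to all $q>1$. The obstruction is the Born-Infeld point charge.

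\begin{proposition}\label{prop:sharp}
If $N\ge2$ and $1\le q\le2-\frac1N$, then there is no constant for which \eqref{eq:main} holds on all the entire spacelike graphs of $\R^{N,1}$.
\end{proposition}

We leave open the range $2-\frac1N<q<2$.

We give three consequences of Theorem \ref{mainteo}. The first one has the conclusion of Allard's regularity theorem \cite{Al}, with no hypothesis on density or flatness.

\begin{corollary}\label{cor:allard}
Let $q>N\ge2$ and let $M\subset\R^{N,k}$ be an entire spacelike graph with $0<\|H\|_{L^q(\mu)}<\infty$. Given $X\in M$, write $M$ as the graph of a map $u$ over its tangent plane at $X$, with origin at $X$. Then
\[
\sup_{B_r}|Du|\le\frac14,\qquad \|D^2u\|_{L^q(B_r)}\le C\|H\|_{L^q(\mu)},\qquad\hbox{where } r=c\,\|H\|_{L^q(\mu)}^{-\frac q{q-N}},
\]
and $c,C>0$ depend only on $N$ and $q$.
\end{corollary}

When $k=1$ we have $d\mu=v\,dx$, $|H|=|\rho|$ and $|A|\ge|D^2u|/v$. Hence every smooth solution of \eqref{eq:BI} with $|Du|<1$, whatever its behaviour at infinity, satisfies
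\begin{equation}\label{eq:weighted}
\int_\RN v^{1-q}\,|D^2u|^q\,dx\le C(N,q)\int_\RN v\,|\rho|^q\,dx,\qquad 2\le q<\infty .
\end{equation}
Since $v\le 1$, both weights improve on \eqref{eq:CZlin}. The estimate passes to minimizers, including those which have light segments.

\begin{corollary}\label{cor:BI}
Let $N\ge3$, $2\le q<\infty$, $m\in[1,2_*]$ and $\rho\in L^q(\RN)\cap L^m(\RN)$. Then $D^2u_\rho\in L^q(\RN)$ and $u_\rho$ satisfies \eqref{eq:weighted}. If $q>N$, then moreover
\begin{equation}\label{eq:boost}
\sup_\RN\frac1v\le 2+C(N,q)\,\|u_\rho\|_{L^\infty}\left(\int_\RN v|\rho|^q\,dx\right)^{\frac1{q-N}} .
\end{equation}
\end{corollary}

The third consequence uses the case $k=N$. As in \cite{JX}, we regard the gradient of a convex function as a spacelike graph.

\begin{corollary}\label{cor:MA}
Let $N\ge2$, $2\le q<\infty$ and let $f\in C^\infty(\RN)$ have positive definite Hessian at every point. Then, the norms being taken in the metric $g=D^2f$,
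\[
\int_\RN|D^3f|_g^q\,\sqrt{\det D^2f}\,dx\le C(N,q)\int_\RN\big|D\log\det D^2f\big|_g^q\,\sqrt{\det D^2f}\,dx .
\]
\end{corollary}

The function $|D^3f|_g^2$ is the quantity estimated by Calabi in \cite{Ca58}; see \cite{Ko} for its use in optimal transport. When $\det D^2f$ is constant, Corollary \ref{cor:MA} is the J\"orgens-Calabi-Pogorelov theorem.

\medbreak

Let us describe the proof of Theorem \ref{mainteo}. Near each point and at small scales, $M$ is almost flat for a suitable observer. We double the scale, changing the observer if necessary, as long as this remains true. In this range of scales the curvature is estimated by harmonic approximation, in the manner of Caffarelli and Peral \cite{CP} and Acerbi and Mingione \cite{AM}. The changes of observer play the role of the affine normalizations in \cite{Caf}.

The main difficulty is to charge to $H$ each loss of flatness. Near a mollified point charge, for instance, flatness is lost in a very large number of disjoint regions where $H=0$, and they must all share the same small source. We distribute the source among them by means of the screened potential
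\[
-\Delta_M\varphi+\lambda^2\varphi=(|H|^2-\lambda^2)_+ .
\]
The key result, Proposition \ref{prop:rigid}, says that flatness passes from the scale $r$ to the scale $2r$ wherever $\varphi$ is small on average. In its proof $\varphi$ is subtracted from each test function, and this absorbs all the terms containing $H$ in three successive applications of the maximum principle. The first one compares $M$ with a maximal graph, given by a theorem of Li \cite{Li}, by maximizing the timelike separation as in the uniqueness arguments of \cite{CTT,SST}. The second one is a Hopf barrier argument. The third one is an Alexandrov-Bakelman-Pucci argument in the spirit of \cite{Cab,Br}, which prevents the induced measure from collapsing. The endpoint $q=2$ also requires a local $L^2$ inequality, which we obtain from a frame adapted to a flag of null subspaces.

The paper is organized as follows. In Sect.~\ref{sec:geom} we collect some facts about spacelike graphs, and in Sect.~\ref{sec:L2} we prove the local $L^2$ inequality. Sect.~\ref{sec:flat} contains the propagation of flatness, which we use in Sect.~\ref{sec:bad} to estimate the set where flatness is lost. Theorem \ref{mainteo} is proved in Sect.~\ref{sec:main}, and the remaining statements in Sect.~\ref{sec:appl}. In the Appendix we prove the form of the Cheng-Yau curvature estimate that we need.

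\section{Spacelike graphs in the pseudo-Euclidean space}\label{sec:geom}

Unless otherwise stated, $c$ and $C$ are positive constants depending only on $N$. No constant depends on $k$. We denote by $|\cdot|$ the Euclidean norm of vectors and matrices, and by $\omega_N$ the volume of the unit ball. If $V$ is tangent or normal to $M$ we set $|V|=|\la V,V\ra|^{1/2}$; the form is positive definite on the tangent spaces and negative definite on the normal spaces, and $|A|$, $|H|$ are defined accordingly. Thus $\la V,V\ra=|V^\top|^2-|V^\perp|^2$ for every $V\in\R^{N,k}$. The symbols $D$, $\Delta_0$ stand for the Euclidean derivative and Laplacian, and $\n$, $\Delta$ for those of $M$. Functions on $M$ are also regarded as functions of $x$.

The induced metric is $g=I-Du^TDu\le I$. Therefore $d\mu\le dx$, $|Df|\le|\n f|$, and
\begin{equation}\label{eq:ginv}
g^{-1}-I\ge0,\qquad \tr(g^{-1}-I)=g^{ij}u_i\cdot u_j=|\n u|^2 .
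\end{equation}
We have $A(\partial_i,\partial_j)=(0,u_{ij})^\perp$ and $|(0,\xi)^\perp|^2=|\xi|^2+g^{ij}(\xi\cdot u_i)(\xi\cdot u_j)$. It follows that
\begin{equation}\label{eq:AD2}
|D^2u|\le|A|,\quad|g^{ij}u_{ij}|\le|H|;\qquad |A|\le C|D^2u|\ \hbox{ and }\ dx\le C\,d\mu\ \hbox{ where }|Du|\le\tfrac12 .
\end{equation}
Since $H=(\Delta x,\Delta u)$, and the normal part of the $i$-th coordinate vector of $\RN$ has squared length $g^{ii}-1$, we also get
\begin{equation}\label{eq:Hcomp}
|\Delta x|\le|H||\n u|,\qquad|\Delta u|=\big(|H|^2+|\Delta x|^2\big)^{1/2}\le|H|(1+|\n u|).
\end{equation}

For $X,Y\in M$ let $l(X,Y)=\la X-Y,X-Y\ra^{1/2}$ be the Lorentz distance, and let $L_R(X)=\{Y\in M;\ l(X,Y)<R\}$ be the Lorentz ball. Given $O\in M$, the function $y(X)=\frac12l(X,O)^2\ge0$ has gradient $(X-O)^\top$, and so
\begin{equation}\label{eq:y}
\n^2y=g+\la A,X-O\ra,\qquad|(X-O)^\perp|\le|\n y|,\qquad|\Delta y-N|\le|H||\n y| .
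\end{equation}
If $u$ is $1$-Lipschitz and $|u|\le\sigma-d$ on $\partial B_\sigma$, with $d>0$, then $|u(x)|\le|x|-d$ outside $B_\sigma$, whence
\begin{equation}\label{eq:proper}
|x|^2-|u(x)|^2\ge d\,|x|\qquad\hbox{for }|x|\ge\sigma .
\end{equation}
Placing the origin at $O$ and taking $\sigma=1$, we see that $y$ is proper on $M$, and that for a constant $C_M$ depending on $M$ and $O$
\begin{equation}\label{eq:vol}
\mu(L_R(O))\le C_MR^{2N}\qquad\forall R\ge1 .
\end{equation}

\medbreak

We now change the observer. Let $P$ be a spacelike $N$-dimensional subspace, let $\pi_P$ be the orthogonal projection onto $P$, and define the Euclidean norm $|V|_P^2=|\pi_PV|^2+|V-\pi_PV|^2$. If $P'$ is the graph of a linear map $P\to P^\perp$ of operator norm at most $\frac12$, then by the singular value decomposition $P'$ is obtained from $P$ by boosts in mutually orthogonal planes, with velocities at most $\frac12$. Hence
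\begin{equation}\label{eq:norms}
3^{-1/2}|V|_P\le|V|_{P'}\le3^{1/2}|V|_P .
\end{equation}
For any $P$ and any $X,Y\in M$ we have $l(X,Y)\le|X-Y|_P\le\sqrt2\,|\pi_P(X-Y)|$. Thus $\pi_P:M\to P$ is an injective and proper local diffeomorphism, hence a diffeomorphism. We denote by $u_{X,P}:P\to P^\perp$ the map whose graph is $M-X$, and we identify $P$ and $P^\perp$ with $\RN$ and $\R^k$. All the previous formulas hold for $u_{X,P}$.

\begin{definition}\label{def:flat}
Let $X\in M$, $r>0$, $\theta>0$ and $u=u_{X,P}$. We say that $(X,P,r)$ is \emph{$\theta$-flat} if $\fint_{B_r}|Du|\,dx<\theta$. The \emph{cell} associated with $(X,P,r)$ is the open subset of $M$
\[
\Cell(X,P,r)=\left\{X+(x,u(x));\ |x|<r,\ |Du(x)|<\tfrac12\right\}.
\]
\end{definition}

By Morrey's inequality, a Lipschitz function on a ball which vanishes at the centre is uniformly small if its gradient is bounded by $2$ and is small in $L^1$. Applying this to $|u|$, we fix $\theta_0=\theta_0(N)\le 40^{-N}/8$ such that
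\begin{equation}\label{eq:height}
\sup_{B_r}|u_{X,P}|\le\frac r{20}\qquad\hbox{whenever $(X,P,r)$ is $\theta_0$-flat.}
\end{equation}
We also fix a smooth function $\chi(p)\in[0,1]$, depending only on $|p|$, which equals $1$ for $|p|\le\frac14$ and $0$ for $|p|\ge\frac12$. A radius is called \emph{dyadic} if it is an integer power of $2$.

\begin{lemma}\label{lem:cells}
Let $(X,P,r)$ be $\theta_0$-flat. Then:
\begin{itemize}
\item[(i)] $|\pi_P(Y-X)|<r/2$ for all $Y\in L_{r/4}(X)$, and $\mu(L_{24r}(X))\le Cr^N$;
\item[(ii)] if $X\in L_R(O)$ and $r\le R$, then $\Cell(X,P,r)\subset L_{4R}(O)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X=0$. By \eqref{eq:height} and \eqref{eq:proper}, with $\sigma=r/2$ and $d=9r/20$, every $Y\in M$ with $|\pi_PY|\ge r/2$ satisfies $|\pi_PY|\le3\,l(X,Y)^2/r$. This gives (i). In (ii) it gives $|\pi_PO|\le3R^2/r$, so that for $|\pi_PY|<r$
\[
l(Y,O)^2=\la Y,Y\ra-2\la Y,O\ra+\la O,O\ra\le r^2+4r|\pi_PO|+R^2\le14R^2. \qedhere
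\]
\end{proof}

The Lorentz distance does not satisfy the triangle inequality. The restriction on the slope in the definition of a cell restores Vitali's covering lemma.

\begin{lemma}\label{lem:cover}
Let $U\subset M$ and suppose that a nonempty cell $\Cell(X,P_X,r_X)$ is assigned to each $X\in U$, the radii being dyadic and bounded above. Then there are at most countably many points $X_j\in U$, with pairwise disjoint cells, such that $U\subset\bigcup_jL_{6r_j}(X_j)$, where $r_j=r_{X_j}$.
\end{lemma}

\begin{proof}
Run through the radii in decreasing order, and select at each stage a maximal family of cells of that radius which are disjoint from each other and from those already selected. For $X\in U$, the cell of $X$ then shares a point $Y$ with a selected cell $\Cell(X_j,P_j,r_j)$ such that $r_j\ge r_X$. The plane $T_YM$ has slope less than $\frac12$ over both $P_X$ and $P_j$. Using \eqref{eq:norms} twice,
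\[
l(X,X_j)\le|Y-X_j|_{P_j}+3|Y-X|_{P_X}\le4\sqrt2\,r_j<6r_j . \qedhere
\]
\end{proof}

Finally, we shall use the following special case of Li's solution of the Dirichlet problem for maximal graphs with acausal boundary data. For $k=1$ it is contained in \cite{BS}.

\begin{theorem}[\cite{Li}]\label{teo:Li}
Let $u\in C^\infty(\overline{B_R},\R^k)$ satisfy $\|Du\|<1$ on $\overline{B_R}$. Then there exists $h\in C^\infty(B_R,\R^k)\cap C(\overline{B_R},\R^k)$, with $\|Dh\|<1$ in $B_R$ and $h=u$ on $\partial B_R$, whose graph has zero mean curvature.
\end{theorem}

\section{A local $L^2$ estimate}\label{sec:L2}

In codimension one, $L^2$ bounds for $A$ follow from the equation satisfied by $v$ (see \cite{BS,BI19,BIMM}). The next proposition is a substitute in any codimension.

\begin{proposition}\label{prop:L2}
For every compactly supported Lipschitz function $\eta$ on $M$,
\begin{equation}\label{eq:L2}
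\int_M\eta^2|A|^2\,d\mu\le C\int_M\big(\eta^2|H|^2+|\n\eta|^2\big)\,d\mu .
\end{equation}
\end{proposition}

\begin{proof}
Adding zero components to $u$, we may assume $k\ge N$. Fix subspaces $W_1\subset\dots\subset W_N$ of $\R^{N,k}$, with $\dim W_i=i$, on which the bilinear form vanishes identically. Since $W_N$ contains no nonzero normal vector, it projects isomorphically onto each tangent space. The Gram-Schmidt process gives smooth maps $n_i:M\to W_i$ whose tangential parts $e_1,\dots,e_N$ are orthonormal. Their normal parts $\nu_i$ then satisfy $\la\nu_i,\nu_j\ra=-\delta_{ij}$. We complete them locally to an orthonormal normal frame $\nu_1,\dots,\nu_k$ and we set $h^\alpha_{js}=\la A(e_j,e_s),\nu_\alpha\ra$. Latin indices run from $1$ to $N$, and $\alpha$ from $1$ to $k$.

The derivatives of $n_i=e_i+\nu_i$ lie in $W_i=\operatorname{span}\{n_1,\dots,n_i\}$, so they are orthogonal to $e_j$ for $j>i$ and to $\nu_\alpha$ for $\alpha>i$. That is, $\la\n_{e_s}e_i,e_j\ra=h^i_{js}$ and $\la\n^\perp_{e_s}\nu_i,\nu_\alpha\ra=-h^\alpha_{is}$ for these indices. By skew-symmetry,
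\begin{equation}\label{eq:conn}
\n_{e_s}e_i=\sum_{j>i}h^i_{js}e_j-\sum_{j<i}h^j_{is}e_j,\qquad
\n^\perp_{e_s}\nu_i=\sum_{\alpha>i}h^\alpha_{is}\nu_\alpha-\sum_{j<i}h^i_{js}\nu_j .
\end{equation}
Consider the globally defined vector fields $Z_i=\sum_sh^i_{is}e_s-\la H,\nu_i\ra e_i$. In $\dv_MZ_i$ the covariant derivatives of $A$ and $H$ cancel by Codazzi's equation, and \eqref{eq:conn} gives
\[
\dv_MZ_i\ge\sum_s\Big[\sum_{j>i}(h^i_{js})^2+\sum_{\alpha>i}(h^\alpha_{is})^2-2\sum_{j<i}h^i_{js}h^j_{is}\Big]-C|H||A| .
\]
Let $Z=\sum_i(N+1-i)Z_i$. For each $s$, a pair $i<j\le N$ contributes to $\dv_MZ$ the amount
\[
(N+1-i)\big[(h^i_{js})^2+(h^j_{is})^2\big]-2(N+1-j)h^i_{js}h^j_{is}\ge(h^i_{js})^2+(h^j_{is})^2 .
\]
Therefore $\dv_MZ\ge S-C|H||A|$, where $S=\sum_s\sum_{\alpha\ne j}(h^\alpha_{js})^2$. The components of $A$ which are missing from $S$ are $h^j_{js}=h^j_{sj}$ with $s\ne j$, and $h^j_{jj}=\la H,\nu_j\ra-\sum_{s\ne j}h^j_{ss}$. Hence $|A|^2\le C(S+|H|^2)$, and
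\[
\dv_MZ\ge c|A|^2-C|H|^2,\qquad|Z|\le C|A| .
\]
We obtain \eqref{eq:L2} on multiplying by $\eta^2$, integrating by parts and using Young's inequality.
\end{proof}

\begin{corollary}\label{cor:growth}
If $H\in L^q(\mu)$ for some $q\in[2,\infty)$ and $O\in M$, then
\[
\sup_{R\ge1}\ R^{-2N}\int_{L_R(O)}|A|^2\,d\mu<\infty .
\]
\end{corollary}

\begin{proof}
The function $\zeta=(1-y/R^2)_+$ has compact support in $L_{2R}(O)$, and $\zeta\ge\frac12$ on $L_R(O)$. By \eqref{eq:y},
\[
\frac3{R^2}\int_M\zeta^2|\n y|^2\,d\mu=\int_M\zeta^3\Delta y\,d\mu\le\int_M\Big(N\zeta^3+\frac{\zeta^2|\n y|^2}{R^2}+R^2\zeta^4|H|^2\Big)d\mu .
\]
Thus $\eta=\zeta^2$ satisfies $\int_M|\n\eta|^2d\mu\le C\int_{L_{2R}(O)}(1+|H|^2)\,d\mu$. The conclusion follows from \eqref{eq:L2}, \eqref{eq:vol} and $|H|^2\le1+|H|^q$.
\end{proof}

\section{Propagation of flatness}\label{sec:flat}

In this section we consider functions $\varphi\in C^2(M)$ which satisfy, for some $\lambda>0$,
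\begin{equation}\label{eq:super}
\varphi\ge0,\qquad\Delta\varphi\le-|H|^2+\lambda^2(1+\varphi)\quad\hbox{on }M .
\end{equation}
We first show that $M$ is close to a maximal graph at the points where $\varphi$ is small.

\begin{lemma}\label{lem:comp}
There is an absolute constant $C_0$ with the following property. Let $\e\in(0,1]$, $R>0$, let $h$ be given by Theorem \ref{teo:Li}, and let $\varphi$ satisfy \eqref{eq:super} with $\lambda R\le\e/C_0$. Then
\[
|u-h|^2\le C_0R^2\Big(\e+\frac\varphi\e\Big)\quad\hbox{in }B_R .
\]
\end{lemma}

\begin{proof}
After a dilation and a translation, $R=1$ and $u(0)=0$. Let $S$ be the graph of $h$. For $X\in M$ and $Y\in S$, both lying over $\overline{B_1}$, we set
\[
t=-\tfrac12\la X-Y,X-Y\ra,\qquad y=\tfrac12\la X,X\ra,\qquad F(X,Y)=e^t+\e e^y-K\varphi(X),
\]
where $K=C_0/(2\e)$ and $C_0=10e^{10}$. Since $|u|\le1$ and $|h|\le2$, we have $t\le\frac92$ and $0\le y\le\frac12$. We claim that $F\le1+2\e$. This proves the lemma, because for $X=(x,u(x))$ and $Y=(x,h(x))$ it gives $\frac12|u-h|^2=t\le e^t-1\le2\e+K\varphi$.

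Assume that $F$ attains at $(X,Y)$ a maximum greater than $1+2\e$. Then $t>0$ and $K\varphi\le e^5$, so that $\varphi(X)\le1$. Neither $X$ nor $Y$ lies over $\partial B_1$, for otherwise both would belong to the same spacelike graph and $t\le0$. Let $W=X-Y$. As $Y$ maximizes $t(X,\cdot)$, the vector $W$ is normal to $S$ at $Y$, and the symmetric operator $B$ on $T_YS$ defined by
\[
\la BV',V'\ra=|V'|^2-\la W,A_S(V',V')\ra
\]
is nonnegative. Since $S$ has zero mean curvature, $\tr B=N$.

Let $\pi:T_XM\to T_YS$ be the orthogonal projection. We move $X$ and $Y$ along geodesics of $M$ and $S$ with initial velocities $V$ and $V'$, where $|V|=1$. At the initial time,
\[
t'=-\la W,V\ra,\qquad t''=-1+2\la\pi V,V'\ra-\la BV',V'\ra-\la W,A(V,V)\ra .
\]
Given $\tau>0$, we choose $V'=(B+\tau I)^{-1}\pi V$, so that the two middle terms add up to at least $\la(B+\tau I)^{-1}\pi V,\pi V\ra$. The normal space of $S$ is negative definite, hence $|\pi V|\ge|V|$ for all $V$, and $\pi\pi^*\ge I$. Summing over an orthonormal basis of $T_XM$, and using the inequality between the harmonic and arithmetic means, we find
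\[
\sum t''\ge-N+\tr\big((B+\tau I)^{-1}\big)-\la W,H\ra\ge-N\tau-|H||W^\perp|,\qquad\sum(t')^2=|W^\top|^2 ,
\]
where $W$ is decomposed with respect to $T_XM$. Moreover $|W^\perp|^2=|W^\top|^2+2t$, so $|W^\perp|\le|W^\top|+3$. The second derivative of $F$ along each of these curves is nonpositive. We add these inequalities and let $\tau\to0$. By \eqref{eq:y} and \eqref{eq:super},
\begin{align*}
0&\ge e^t\big(|W^\top|^2-|H||W^\top|-3|H|\big)+\e e^y\big(N-|H||\n y|+|\n y|^2\big)+K|H|^2-2K\lambda^2\\
&\ge\e N-3e^5|H|+(K-e^5)|H|^2-2K\lambda^2\ \ge\ \e\big(N-\tfrac12\big)-2K\lambda^2 .
\end{align*}
Since $2K\lambda^2\le\e/C_0$, this is a contradiction.
\end{proof}

\begin{proposition}\label{prop:rigid}
For every $\theta\in(0,\theta_0]$ there exists $\delta=\delta(N,\theta)>0$ with the following property. Let $(X,P,r)$ be $\theta$-flat, let $u=u_{X,P}$, and let $\varphi$ satisfy \eqref{eq:super} with $\lambda r\le\delta$. If
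\begin{equation}\label{eq:phismall}
\int_{B_r}\chi(Du)\min\{\varphi,1\}\,dx\le\delta r^N,
\end{equation}
then $(X,P',2r)$ is $\theta$-flat for some $P'$.
\end{proposition}

\begin{proof}
We may assume that $X=0$, $P=\RN$ and $r=1$. It is enough to consider a sequence of graphs $M_j\subset\R^{N,k_j}$ and functions $\varphi_j$ satisfying the hypotheses with $\delta=\delta_j\to0$, and to prove that the conclusion holds for large $j$. We omit the index $j$, and $o(1)$ denotes quantities which tend to zero uniformly on the sets under consideration. The proof consists of three steps.

\medbreak
\noindent\textbf{Step 1:} After an isometry of $\R^{N,k}$, the point $X$ lies over $B_1$, and there are numbers $K\to\infty$ and points $x_0\in B_2$ such that $\psi=K\varphi$ satisfies
\begin{equation}\label{eq:psi}
\psi(x_0)=o(1),\qquad\Delta\psi\le-K|H|^2+o(1)(1+\psi),\qquad|u|^2\le\tfrac12\psi+o(1)\ \hbox{ on bounded sets.}
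\end{equation}

Let $R=\delta^{-1/8}$, $\e=\delta^{1/2}$ and $K=12C_0R^2/\e=12C_0\delta^{-3/4}$. The second relation in \eqref{eq:psi} follows from \eqref{eq:super}, since $K\delta^2\to0$. For large $j$, Lemma \ref{lem:comp} gives
\begin{equation}\label{eq:uh}
|u-h|^2\le\tfrac1{12}\psi+o(1)\quad\hbox{in }B_R .
\end{equation}
As $\theta\le40^{-N}/8$, the set $\{|Du|\le\frac14\}$ fills at least one half of any ball of radius $\frac1{40}$ contained in $B_1$. By \eqref{eq:phismall}, each such ball contains a point where $\varphi\le C\delta$, and so $\psi=o(1)$. At these points $|h|\le\frac1{20}+o(1)$ by \eqref{eq:height} and \eqref{eq:uh}. Since $h$ is $1$-Lipschitz, it follows that $|h|\le\frac18$ on $\overline{B_1}$.

Let $y=\frac12(|x|^2-|h(x)-h(0)|^2)$. By \eqref{eq:proper}, $y\ge\frac38|x|$ for $|x|\ge1$, so $\{y\le R/4\}$ is a compact subset of $B_R$. Theorem \ref{teo:CY} and \eqref{eq:AD2} then yield $|D^2h|\le CR^{-1/2}$ for $|x|^2\le R/8$. Hence, setting $p=Dh(0)$,
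\[
h(x)=h(0)+px+o(1)\ \hbox{ on bounded sets},\qquad\|p\|\le\tfrac18+o(1).
\]
We take the graph $P'$ of $p$ as the new horizontal plane, and $(0,h(0))$ as the new origin. By \eqref{eq:norms}, bounded subsets of $M$ in the new coordinates are bounded in the old ones, uniformly in $j$, and the new height of the point $(x,u(x))$ is at most $\sqrt3\,|u(x)-h(0)-px|$. Together with \eqref{eq:uh}, this gives the third relation in \eqref{eq:psi}. Again by \eqref{eq:norms}, $X$ now lies over $B_1$, and the points found above, where $\psi=o(1)$, lie over $B_2$.

\medbreak
\noindent\textbf{Step 2:} For any fixed $a\in\RN$ and $\sigma>0$, the minimum of $\psi$ on $\overline{B_\sigma(a)}$ tends to zero.

\smallbreak
Suppose that $\psi\ge c_0>0$ on $\overline{B_\sigma(a)}$ along a subsequence. On the annulus $\Omega=\{\sigma\le|x-a|\le s\}$, where $s=|a|+\sigma+3$, consider
\[
\beta(x)=\gamma\big(e^{-N|x-a|^2/\sigma^2}-e^{-Ns^2/\sigma^2}\big).
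\]
We fix $\gamma>0$ so small that $\beta\le\min\{c_0/2,1\}$, $|D\beta|\le1$ and $|D^2\beta|\le1$. For large $j$ we have $x_0\in\Omega$, and there is $c_1>0$, independent of $j$, such that $\beta(x_0)\ge c_1$ and $\Delta_0\beta\ge c_1$ in $\Omega$. The function
\[
F=\beta+|u|^2-\psi\le\beta-\tfrac12\psi+o(1)
\]
is at most $o(1)$ on $\partial\Omega$, while $F(x_0)\ge c_1-o(1)$. Thus it has a positive interior maximum, at which $\psi\le3$ and $|u|\le2$. At this point \eqref{eq:ginv} and \eqref{eq:Hcomp} give
\[
\Delta\beta=g^{ij}\beta_{ij}+D\beta\cdot\Delta x\ge c_1-|\n u|^2-|H||\n u|,\qquad\Delta|u|^2\ge2|\n u|^2-4|H|(1+|\n u|).
\]
Since $K\to\infty$, we reach the contradiction
\[
0\ge\Delta F\ge c_1+|\n u|^2-5|H||\n u|-4|H|+K|H|^2-o(1)\ge c_1-o(1).
\]

\medbreak
\noindent\textbf{Step 3:} $\int_{B_3}|Du|^2\,dx\to0$.

\smallbreak
Let $G=\psi-|u|^2$, so that $\frac12\psi-o(1)\le G\le\psi$ on $\overline{B_4}$. For $a\in\overline{B_3}$ let $F_a=G+\frac12|x-a|^2$, and let $\Gamma$ be the compact set of the points at which some $F_a$ attains its minimum over $\overline{B_4}$. By Step 2, applied to finitely many small balls covering $\overline{B_3}$, these minima are at most $o(1)$, uniformly in $a$. At a minimum point $x$ of $F_a$ we thus have
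\[
|x-a|+\psi(x)+|u(x)|=o(1).
\]
In particular $x$ is an interior point, $a=x+DG(x)$, and the matrix $D^2F_a=I+D^2G$ is nonnegative and coincides with the covariant Hessian of $F_a$. By \eqref{eq:ginv}, \eqref{eq:Hcomp} and \eqref{eq:psi},
\begin{align*}
\tr\big(g^{-1}(I+D^2G)\big)&=\Delta\psi-2|\n u|^2-2u\cdot\Delta u+N+|\n u|^2+(x-a)\cdot\Delta x\\
&\le N-|\n u|^2+|H|(1+|\n u|)-K|H|^2+o(1)\le N+o(1).
\end{align*}
By the inequality between the geometric and arithmetic means, $\det(I+D^2G)\le(1+o(1))\det g$ on $\Gamma$. The image of $\Gamma$ under $x\mapsto x+DG(x)$ contains $B_3$, and $\Gamma\subset B_{3+o(1)}$. Since $\det g\le1-|Du|^2/N$, the area formula gives
\[
|B_3|\le(1+o(1))\int_\Gamma\det g\,dx\le|B_3|-\frac1N\int_{B_3}|Du|^2\,dx+o(1).
\]
This proves Step 3. As $X$ lies over $B_1$, the triple $(X,P',2)$ is $\theta$-flat for large $j$.
\end{proof}

\section{The measure of the non-flat set}\label{sec:bad}

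Fix $\theta\in(0,\theta_0]$. We say that $r$ is a \emph{flat scale} at $X\in M$ if $(X,P,r)$ is $\theta$-flat for some $P$. For a given $r$ this is an open condition on $X$, and for a given $X$ all the small scales are flat, with $P=T_XM$. For $s>0$ we define the Borel set
\[
E_s=\{X\in M;\ \hbox{some dyadic $r\le s$ is not a flat scale at $X$}\}.
\]

\begin{proposition}\label{prop:bad}
For $2\le q<\infty$ we have
\[
\int_0^\infty s^{-q-1}\mu(E_s)\,ds\le C(N,q,\theta)\int_M|H|^q\,d\mu .
\]
\end{proposition}

\begin{proof}
In this proof the constants may depend on $q$ and $\theta$, and we assume that $H\in L^q(\mu)$.

\medbreak
\noindent\textbf{Step 1:} For each $\lambda>0$ there is a function $\varphi$ satisfying \eqref{eq:super} and
\begin{equation}\label{eq:mass}
\lambda^2\int_M\varphi\,d\mu\le\int_{\{|H|>\lambda\}}|H|^2\,d\mu .
\end{equation}
If $q=2$, then $\eta=\min\{\varphi,1\}$ and $f=\eta|A|+|\n\eta|$ also satisfy
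\begin{equation}\label{eq:f}
\int_Mf^2\,d\mu\le C\int_M|H|^2\,d\mu .
\end{equation}

The function $(|H|^2-\lambda^2)_+$ is locally Lipschitz, and it is integrable because $q\ge2$. Let $\varphi_i$ be the classical solution of
\[
-\Delta\varphi_i+\lambda^2\varphi_i=(|H|^2-\lambda^2)_+
\]
on the part of $M$ lying over $B_i$, with zero boundary values. By the maximum principle the $\varphi_i$ are nonnegative and increase with $i$. Their outer normal derivatives are nonpositive, so integrating the equation we get \eqref{eq:mass} for $\varphi_i$. The limit $\varphi$ satisfies \eqref{eq:mass} and solves the same equation on $M$. It is of class $C^2$ by elliptic regularity, and \eqref{eq:super} follows. If $q=2$, testing the equation with $\eta_i=\min\{\varphi_i,1\}$ gives $\int|\n\eta_i|^2d\mu\le\int|H|^2d\mu$. We apply Proposition \ref{prop:L2} to $\eta_i$, extended by zero, and obtain \eqref{eq:f} by lower semicontinuity.

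\medbreak
\noindent\textbf{Step 2:} The case $q>2$.

\smallbreak
For $X\in E_s$, let $2r\le s$ be the least dyadic scale which is not flat at $X$, and choose $P$ such that $(X,P,r)$ is $\theta$-flat. If $\lambda s\le\delta$, Proposition \ref{prop:rigid} implies that
\begin{equation}\label{eq:philarge}
\int_{B_r}\chi(Du)\min\{\varphi,1\}\,dx>\delta r^N,\qquad u=u_{X,P} .
\end{equation}
In particular $r^N\le C\int_{\Cell(X,P,r)}\varphi\,d\mu$. We take $\lambda=\delta/s$. By Lemma \ref{lem:cover}, Lemma \ref{lem:cells}-(i) and \eqref{eq:mass},
\[
\mu(E_s)\le C\sum_jr_j^N\le C\int_M\varphi\,d\mu\le Cs^2\int_{\{|H|>\delta/s\}}|H|^2\,d\mu .
\]
We multiply by $s^{-q-1}$ and integrate. Since $q>2$, Fubini's theorem gives the result.

\medbreak
\noindent\textbf{Step 3:} The case $q=2$.

\smallbreak
We keep $\lambda$ fixed. Let $s\le\delta/\lambda$ and let $(X,P,r)$ be as in Step 2. We claim that, for some $\e=\e(N,\theta)>0$,
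\begin{equation}\label{eq:flarge}
\int_{\Cell(X,P,4r)}f\,d\mu\ge\e r^{N-1}.
\end{equation}
Suppose not, and normalize $X=0$, $r=1$. By \eqref{eq:AD2}, the derivatives of $G_0=\eta\chi(Du)$ and $G_1=G_0\,Du$ are bounded by $Cf$, and they vanish almost everywhere on $\{|Du|\ge\frac12\}$. If $\bar G_i$ is the mean of $G_i$ over $B_1$, Poincar\'e's inequality gives $\int_{B_4}|G_i-\bar G_i|\,dx\le C\e$. By \eqref{eq:philarge} we have $\bar G_0\ge\delta/\omega_N$, and the matrix $p=\bar G_1/\bar G_0$ satisfies $|p|\le\frac12$. From the identity $\bar G_0(Du-p)=(G_1-\bar G_1)-(G_0-\bar G_0)Du$ we deduce that
\[
\int_{B_4}|Du-p|\,dx\le C\e .
\]
If $\e$ is small, it follows that $|u(x)-px|\le\frac12$ on $\overline{B_4}$.

Let $P'$ be the graph of $p$ and let $x'=\pi_{P'}(x,u(x))$. By \eqref{eq:norms}, the map $x\mapsto x'$ is $\sqrt6$-Lipschitz, and $|x'|\ge2\sqrt3-\sqrt3/2>2$ when $|x|=4$. Hence the connected set $\{|x'|<2\}$ is contained in $\{|x|<4\}$. Moreover $|Du_{X,P'}(x')|\le C|Du(x)-p|$. This is trivial if $|Du-p|\ge\frac14$. Otherwise a tangent vector $V=(e,Du\,e)$ satisfies $|\pi_{P'}V|^2\ge\la V,V\ra\ge\frac7{16}|e|^2$ and $|V-\pi_{P'}V|\le\sqrt3\,|(Du-p)e|$, which gives the bound. Consequently $\int_{B_2}|Du_{X,P'}|\,dx'\le C\e$. For small $\e$ this means that $2r$ is a flat scale, a contradiction. Thus \eqref{eq:flarge} holds.

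Since $\mu(\Cell(X,P,4r))\le Cr^N$, for a small $c$ the set $\{f\le c/r\}$ contributes at most $\frac\e2r^{N-1}$ to \eqref{eq:flarge}. As $r\le s$, we get
\[
r^N\le Cs\int_{\Cell(X,P,4r)\cap\{f>c/s\}}f\,d\mu .
\]
Lemma \ref{lem:cover}, applied to the cells of radius $4r$, and Lemma \ref{lem:cells}-(i) give $\mu(E_s)\le Cs\int_{\{f>c/s\}}f\,d\mu$. By Fubini's theorem and \eqref{eq:f},
\[
\int_0^{\delta/\lambda}s^{-3}\mu(E_s)\,ds\le C\int_Mf^2\,d\mu\le C\int_M|H|^2\,d\mu ,
\]
and we conclude by letting $\lambda\to0$.
\end{proof}

\section{The Calder\'on-Zygmund inequality}\label{sec:main}

It remains to estimate the curvature at the flat scales. Let $\Lambda\ge1$ be a parameter, to be chosen at the end of the proof, and set
\[
\theta=\min\{\theta_0,\Lambda^{-15}\},\qquad b=|A|+\Lambda^2|H|,\qquad a(X,P,r)=\Big(r^{-N}\int_{\Cell(X,P,r)}b^{3/2}\,d\mu\Big)^{2/3}.
\]
The constants below do not depend on $\Lambda$, unless this is indicated.

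\begin{lemma}\label{lem:lin}
There is $C_1=C_1(N)>\omega_N^{-2/3}$ with the following property. Let $(X,P,r)$ be $\theta$-flat, let $\lambda>0$, and assume that $a=a(X,P,r)$ satisfies $a\le\Lambda\lambda$ and $\min\{a,1/r\}\le32\lambda$. Then
\[
\mu\big(\{|A|>C_1\lambda\}\cap L_{r/4}(X)\big)\le C\Lambda^{-1}r^N .
\]
\end{lemma}

\begin{proof}
By scaling, $r=1$. Let $u=u_{X,P}$ and $G_i=\chi(Du)u_i$. By \eqref{eq:AD2} we have $|DG|\le C|A|\,\mathbf 1_{\{|Du|<1/2\}}$. We write
\[
\Delta_0G_i=\sum_j\partial_jF_{ij},\qquad F_{ij}=\partial_jG_i-\partial_iG_j+\delta_{ij}\sum_s\partial_sG_s .
\]
Where $|Du|<\frac14$ we have $F_{ij}=\delta_{ij}\Delta_0u$ and $|\Delta_0u|\le|H|+C|Du|^2|A|$. Elsewhere we use $|F|\le C|DG|$. In both cases
\[
|F|\le C\big(|H|+|Du||A|\big)\mathbf 1_{\{|Du|<1/2\}} .
\]
Since $\frac45=\frac23+\frac2{15}$, H\"older's inequality and the flatness give, with norms taken in $B_1$,
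\[
\|F\|_{L^{5/4}}\le C\big(\Lambda^{-2}+\|Du\|_{L^{15/2}}\big)a\le C\big(\Lambda^{-2}+\theta^{2/15}\big)a\le C\lambda/\Lambda .
\]
Let $G_i'$ be the Newtonian potential of $\sum_j\partial_j(F_{ij}\mathbf 1_{B_1})$, so that $G''=G-G'$ is harmonic in $B_1$. The classical estimates \cite[Lemma 7.12 and Theorem 9.9]{GT} give $\|G'\|_{W^{1,5/4}}\le C\lambda/\Lambda$. The constant does not depend on $k$, since by the Marcinkiewicz-Zygmund theorem a bounded operator on $L^{5/4}$ extends to Hilbert space valued functions with the same norm. By the interior estimates for harmonic functions,
\[
\sup_{B_{1/2}}|DG''|\le C\min\{\|DG''\|_{L^1},\|G''\|_{L^1}\}\le C\min\{a,1\}+C\lambda\le C\lambda .
\]
At the points of $B_{1/2}$ where $|Du|<\frac14$ and $|DG'|\le\lambda$, we thus have $|A|\le C|DG|\le C_1\lambda$. The remaining points have measure at most $C\theta+C\Lambda^{-5/4}$, and we conclude by Lemma \ref{lem:cells}-(i).
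\end{proof}

\begin{proof}[Proof of Theorem \ref{mainteo}]
We may assume that $H\in L^q(\mu)$. We fix $O\in M$ and write $L_R=L_R(O)$.

\medbreak
\noindent\textbf{Step 1:} If $\lambda R\ge1$, then
\begin{equation}\label{eq:goodlambda}
\mu\big(\{|A|>C_1\lambda\}\cap L_R\big)\le\mu(E_{1/\lambda})+\frac C{\Lambda\lambda^{3/2}}\int_{L_{4R}\cap\{b>c\lambda\}}b^{3/2}\,d\mu .
\end{equation}

Let $U=(\{|A|>C_1\lambda\}\cap L_R)\setminus E_{1/\lambda}$. For $X\in U$ and each dyadic $r\le1/\lambda$ we choose $P$ such that $(X,P,r)$ is $\theta$-flat, taking $P=T_XM$ when $r$ is small. We denote by $\Cell_X(r)$ and $a_X(r)$ the corresponding cell and average. By Lemma \ref{lem:cells}-(ii), $\Cell_X(r)\subset L_{4R}$. We have
\begin{equation}\label{eq:limit}
\lim_{r\to0}a_X(r)=\omega_N^{2/3}\,b(X)>\lambda .
\end{equation}
Furthermore, since $\mu(\Cell_X(r))\le\omega_Nr^N$, there is $c>0$ such that
\begin{equation}\label{eq:trunc}
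a_X(r)^{3/2}\,r^N\le2\int_{\Cell_X(r)\cap\{b>c\lambda\}}b^{3/2}\,d\mu\qquad\hbox{whenever }a_X(r)>\lambda .
\end{equation}

Let $U_1$ be the set of the points $X\in U$ such that $a_X(r)>\Lambda\lambda$ for some dyadic $r\le1/\lambda$, and apply Lemma \ref{lem:cover} to these cells. By Lemma \ref{lem:cells}-(i), $U_1$ is covered by sets of total measure at most $C\sum_jr_j^N$. By \eqref{eq:trunc}, this is bounded by the last term in \eqref{eq:goodlambda}.

For $X\in U\setminus U_1$, let $r$ be the largest dyadic radius such that $32r\le1/\lambda$ and $a_X(r)>\lambda$. It exists by \eqref{eq:limit}. Let $r^*=32r$. By maximality, either $a_X(r^*)\le\lambda$ or $32r^*>1/\lambda$. Moreover $a_X(r^*)\le\Lambda\lambda$. Hence Lemma \ref{lem:lin} applies at the scale $r^*$, and gives
\[
\mu\big(\{|A|>C_1\lambda\}\cap L_{8r}(X)\big)\le C\Lambda^{-1}r^N .
\]
We apply Lemma \ref{lem:cover} to the cells $\Cell_X(r)$. Then $U\setminus U_1$ is covered by sets of total measure at most $C\Lambda^{-1}\sum_jr_j^N$, and \eqref{eq:goodlambda} follows again from \eqref{eq:trunc}.

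\medbreak
\noindent\textbf{Step 2:} Conclusion.

\smallbreak
From now on the constants may also depend on $q$. As we do not know yet that $A\in L^q(\mu)$, we truncate. Given $T>0$, let $w(\lambda)=\lambda\min\{\lambda,T\}^{q-2}\le\lambda^{q-1}$ and
\[
J(R,t)=\int_t^\infty w(\lambda)\,\mu\big(\{|A|>\lambda\}\cap L_R\big)\,d\lambda\le T^{q-2}\int_{L_R}|A|^2\,d\mu .
\]
We use \eqref{eq:goodlambda} with $\lambda/C_1$ in place of $\lambda$, together with $b\le2\max\{|A|,\Lambda^2|H|\}$. For $\lambda R\ge C_1$, and with a new constant $c\in(0,1)$,
\begin{align*}
\mu\big(\{|A|>\lambda\}\cap L_R\big)\le\mu(E_{C_1/\lambda})&+\frac C{\Lambda\lambda^{3/2}}\int_{L_{4R}\cap\{|A|>c\lambda\}}|A|^{3/2}\,d\mu\\
&+\frac{C\Lambda^2}{\lambda^{3/2}}\int_{\{\Lambda^2|H|>c\lambda\}}|H|^{3/2}\,d\mu .
\end{align*}
We multiply by $w(\lambda)$ and integrate over $(t,\infty)$. By Proposition \ref{prop:bad} and Fubini's theorem, the first and the third term contribute at most $C(\Lambda)\int_M|H|^qd\mu$. For the second term, we observe that if $z>ct$ then
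\[
z^{3/2}\int_t^{z/c}\lambda^{-3/2}w(\lambda)\,d\lambda\le Cz\,w(z)\le C\int_{z/2}^zw(\lambda)\,d\lambda\le C\int_{ct/2}^zw(\lambda)\,d\lambda ,
\]
and we apply this with $z=|A|$. Setting $\kappa=\max\{4,2/c\}$, we obtain
\begin{equation}\label{eq:iter}
J(R,t)\le\frac{C_2}\Lambda\,J(\kappa R,t/\kappa)+C(\Lambda)\int_M|H|^q\,d\mu\qquad\hbox{whenever }Rt\ge C_1 ,
\end{equation}
where $C_2\ge1$ and $\kappa$ depend only on $N$ and $q$. We now choose $\Lambda=2C_2\kappa^{2N}$. The product $Rt$ is the same on both sides of \eqref{eq:iter}, so we can iterate:
\[
J(R,t)\le2^{-i}\kappa^{-2Ni}\,T^{q-2}\int_{L_{\kappa^iR}}|A|^2\,d\mu+2C(\Lambda)\int_M|H|^q\,d\mu\qquad\forall i\ge1 .
\]
By Corollary \ref{cor:growth}, the first term tends to zero as $i\to\infty$. Letting $R\to\infty$, then $T\to\infty$ and $t\to0$, we obtain \eqref{eq:main} by monotone convergence.
\end{proof}

\section{Point charges and applications}\label{sec:appl}

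\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $\rho\in C_c^\infty(B_1)$ be radial and nonnegative, with $\rho(0)>0$ and $\int_0^1\rho(t)t^{N-1}dt=1$. For $\e\in(0,\frac12)$ set
\[
\rho_\e(x)=\e^{-N}\rho(x/\e),\qquad F(r)=r^{1-N}\int_0^r\rho_\e(t)t^{N-1}\,dt .
\]
A radial function with $u'=-F/\sqrt{1+F^2}$ is a smooth solution of \eqref{eq:BI} with datum $\rho_\e$, and $v=(1+F^2)^{-1/2}$. For $r\le\e$ we have $F\ge cr\e^{-N}$, where the constants may depend on $\rho$ and $q$ but not on $\e$. Therefore
\[
\int_M|H|^q\,d\mu\le C\e^{-Nq}\int_0^\e\frac{\e^N}r\,r^{N-1}\,dr=C\e^{2N-1-Nq}.
\]
For $\e<r<1$ we have $F=r^{1-N}$ and $v\ge r^{N-1}/\sqrt2$, and $N-1$ principal curvatures have modulus $F/r=r^{-N}$. Hence
\[
\int_M|A|^q\,d\mu\ge c\int_\e^1r^{2N-2-Nq}\,dr .
\]
Let $\e\to0$. If $q<2-\frac1N$, the integral of $|H|^q$ tends to zero and that of $|A|^q$ does not. If $q=2-\frac1N$, the former is bounded and the latter diverges.
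\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:allard}]
The function $f=\min\{|Du|,\frac12\}$ vanishes at the origin. By \eqref{eq:AD2} and Theorem \ref{mainteo},
\[
\int_\RN|Df|^q\,dx\le\int_{\{|Du|<1/2\}}|D^2u|^q\,dx\le C\int_M|A|^q\,d\mu\le C(N,q)\int_M|H|^q\,d\mu .
\]
Morrey's inequality gives $f(x)\le C(N,q)|x|^{1-N/q}\|H\|_{L^q(\mu)}$. If $c$ is small, then $f\le\frac14$ on $B_r$, and both assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BI}]
We may assume $\rho\ne0$. Let $\rho_j$ be standard mollifications of $\rho$. The minimizers $u_j$ of $I_{\rho_j}$ are smooth solutions of \eqref{eq:BI} with $|Du_j|<1$, and they converge uniformly to $u=u_\rho$ (see \cite[Remarks 3.4 and 5.5]{BDP} and \cite[Sect.~4]{BI19}). By \eqref{eq:weighted}, $D^2u_j$ is bounded in $L^q(\RN)$. Up to a subsequence, $D^2u_j\rightharpoonup D^2u$ in $L^q$ and $v_j\to v$ almost everywhere. Thus $\int v_j|\rho_j|^qdx\to\int v|\rho|^qdx$, and for any $\e>0$
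\[
(v_j+\e)^{\frac{1-q}q}D^2u_j\rightharpoonup(v+\e)^{\frac{1-q}q}D^2u\quad\hbox{in }L^q(\RN).
\]
We get \eqref{eq:weighted} by lower semicontinuity, letting $\e\to0$ and recalling that $v>0$ almost everywhere \cite[Proposition 2.7]{BDP}.

If $q>N$, then $Du_j\to Du$ locally uniformly, so it suffices to prove \eqref{eq:boost} for a bounded smooth solution $u$. The estimate is clear where $|Du|<\frac12$. At a point $X$ where $|Du|\ge\frac12$, consider the unit tangent vector $e=v^{-1}(Du/|Du|,|Du|)$ and the unit normal vector $\nu=v^{-1}(Du,1)$. With $r$ as in Corollary \ref{cor:allard}, the graph contains a point $X+re+\tau\nu$ with $|\tau|\le r/4$. Its last coordinate exceeds that of $X$ by at least $r/(4v)$. Hence $1/v\le8\|u\|_{L^\infty}/r$, which gives \eqref{eq:boost}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:MA}]
Let $\Phi(x)=\frac12(x+Df(x),x-Df(x))\in\R^{N,N}$. The map $x\mapsto x+Df(x)$ is a diffeomorphism of $\RN$, and $\la\Phi_i,\Phi_j\ra=f_{ij}$. So $\Phi$ parametrizes an entire spacelike graph with induced metric $g=D^2f$. The vectors $n_s=\frac12(e_s-Df_s,e_s+Df_s)$, where $e_1,\dots,e_N$ is the standard basis of $\RN$, are normal to it and satisfy
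\[
\la n_i,n_j\ra=-f_{ij},\qquad\la\Phi_{ij},n_s\ra=\tfrac12f_{ijs} .
\]
Therefore $|A|=\frac12|D^3f|_g$ and $|H|=\frac12|D\log\det D^2f|_g$, and the result is \eqref{eq:main}.
\end{proof}

\appendix
\section{A curvature estimate for maximal graphs}

The following estimate is due in essence to Cheng and Yau \cite{CY} for $k=1$, and to Jost and Xin \cite{JX} in general. We include a proof because we need a local statement with a constant independent of $k$.

\begin{theorem}\label{teo:CY}
Let $N\ge2$ and let $S\subset\R^{N,k}$ be a smooth spacelike graph over an open ball, with $H=0$. Let $O\in S$ and $y=\frac12l(\cdot,O)^2$. If $\{y\le R^2\}$ is compact, then $|A|\le C(N)/R$ on $\{y\le R^2/4\}$.
\end{theorem}

\begin{proof}
By scaling, $R=1$. We have $\Delta y=N$, and Gauss' equation gives $\Ric(V,V)=\sum_i|A(V,e_i)|^2$. Consider a point where $|\n y|(1-y)^N$ attains its positive maximum on $\{y\le1\}$. Let $e_1=\n y/|\n y|$ and $t=|\n y|^2/(1-y)$. The first order conditions read $y_{11}=Nt$ and $y_{1j}=0$ for $j>1$. By \eqref{eq:y},
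\[
\Ric(\n y,\n y)\ge|A(e_1,e_1)|^2|\n y|^2\ge(y_{11}-1)^2,\qquad|\n^2y|^2\ge y_{11}^2+\frac{(N-y_{11})^2}{N-1}.
\]
Using Bochner's formula we obtain
\begin{align*}
0\ge|\n y|^2\,\Delta\log\big(|\n y|(1-y)^N\big)&=|\n^2y|^2+\Ric(\n y,\n y)-2y_{11}^2-N(Nt+t^2)\\
&\ge\frac{N^2(t-1)^2}{N-1}+(Nt-1)^2-N^2t^2-N(Nt+t^2).
\end{align*}
The coefficient of $t^2$ is $\frac N{N-1}>0$. Hence $t\le C$ at the maximum point, and so $|\n y|\le C$ on $\{y\le\frac12\}$.

Next, Simons' identity in $\R^{N,k}$ (see \cite{Is,JX}) gives, for $H=0$,
\[
\Delta|A|^2\ge2\sum_{\alpha,\beta}\Big(\sum_{i,j}h^\alpha_{ij}h^\beta_{ij}\Big)^2\ge\frac2{N^2}|A|^4 ,
\]
where the last inequality holds because the Gram matrix in parentheses has trace $|A|^2$ and rank at most $N^2$. At a positive maximum of $|A|^2(\frac12-y)^2$ on $\{y\le\frac12\}$ we therefore have
\[
0\ge\Delta\log\big(|A|^2(\tfrac12-y)^2\big)\ge\frac2{N^2}|A|^2-\frac{6|\n y|^2}{(\frac12-y)^2}-\frac{2N}{\frac12-y}.
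\]
Thus $|A|(\frac12-y)\le C$ on $\{y\le\frac12\}$, and the conclusion follows.
\end{proof}

\end{document}
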